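# The Eyring–Kramers law and Langer's nucleation rate for the three-dimensional stochastic Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp small-noise asymptotics for the metastable transition time and the spectral gap of the renormalised Allen–Cahn equation with space-time white noise on a three-dimensional torus (the dynamical $\Phi^4_3$ model). The results hold without ultraviolet cutoff, from deterministic initial data, on tori of every size, and with or without an external field. The prefactor is a ratio of Carleman–Fredholm determinants. On large tori with a field we obtain Langer's formula for the nucleation rate. The proof uses correlation inequalities to compare the low spectrum, with asymptotically sharp constants, to that of a finite-dimensional diffusion.

## 1. Introduction

Fix $L>0$ and $0\le h<2/(3\sqrt3)$. On $\mathbb T=(\mathbb R/L\mathbb Z)^3$ we study the limit as $\ell\to0$ of

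$$
\partial_t\Phi=\Delta\Phi+\Phi-\Phi^3+h+(3\varepsilon a_\ell-\varepsilon^2b_\ell)\Phi+\sqrt{2\varepsilon}\,\xi_\ell .\tag{1}
$$

Here $\xi_\ell$ is space-time white noise mollified in space at scale $\ell$. The Wick constant is $a_\ell=\mathbb EX_\ell^2$, where $X_\ell$ is the stationary solution of $(\partial_t-\Delta+1)X_\ell=\sqrt2\,\xi_\ell$. The constant $b_\ell$ is the usual logarithmically divergent one. It does not depend on $\varepsilon$, and its finite part is arbitrary.

Put $\alpha=3/5$. Let $E$ be the closure of the smooth functions in the $\mathcal C^{-\alpha}$ norm
$$\|\varphi\|_E=\sup_{0<t\le1}t^{\alpha/2}\|e^{t\Delta}\varphi\|_\infty .$$
The limit of (1) is a continuous Feller process in $E$ [Ha, MW]. It is reversible for the $\Phi^4_3$ measure $\nu$. Let $0=\lambda_0\le\lambda_1\le\cdots$ be the min–max values of minus its generator on $L^2(\nu)$.

### Previous results

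In finite dimension, the Eyring–Kramers law was proved by Bovier, Eckhoff, Gayrard and Klein [BEGK]. Barret, Bovier and Méléard [BBM] obtained estimates uniform in the dimension for a discretised one-dimensional equation, as a step towards stochastic PDEs.

* **Dimension one.** The law is due to Berglund and Gentz [BG] and Barret [Ba]. Spectral versions are in [BrD, EK].
* **Dimension two.** For $h=0$ and $L<2\pi$, Berglund, Di Gesù and Weber [BDW] proved it for Galerkin approximations. Tsatsoulis and Weber [TW] passed to the limiting equation.
* **Dimension three.** Here $\nu$ is singular with respect to the free field. Known results include large deviations [HW, KM], a log-Sobolev inequality with a non-sharp constant [BD], and large-volume upper bounds on the gap [CGW]. For $h=0$ and $L<2\pi$, Barashkov and Laarne [BL] computed the ratio of partition functions that gives the transition-state frequency of the wave equation. They point out that no three-dimensional counterpart of [BDW] had been proved.

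### Results

Let $u_-<u_0<u_+$ be the roots of $u^3-u=h$. Put

$$
S(u)=\int_{\mathbb T}\Big(\tfrac12|\nabla u|^2+\tfrac14u^4-\tfrac12u^2-hu\Big),\qquad H_u=-\Delta+3u^2-1,\qquad G=(1-\Delta)^{-1}.
$$

Let $S_*$ be the least energy of a critical point of $S$ other than $u_\pm$. Let $\mathcal M$ be the set of such critical points with energy $S_*$, and put $\Gamma=S_*-S(u_-)$. We shall see that $\Gamma>0$ and that, for $u\in\mathcal M$, the operator $H_u$ has exactly one negative eigenvalue, $-\kappa(u)$.

Call a bounded set $\mathcal I\subset E$ *attracted to* $u_\pm$ if the solutions with $\varepsilon=0$ started in $\mathcal I$ converge to $u_\pm$ in $L^\infty$, uniformly over $\mathcal I$. Any single point of the basin of attraction qualifies. Let $B_\pm\subset E$ be closed balls around $u_\pm$. Their radius is fixed, and small enough that $B_\pm$ is attracted to $u_\pm$ and that every element of $B_-$ has smaller spatial mean than every element of $B_+$.

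Let $\tau$ be the hitting time of $B_+$. Put $(\pi_-,\pi_+)=(\frac12,\frac12)$ if $h=0$, and $(\pi_-,\pi_+)=(0,1)$ if $h>0$. Define the rate $k_\varepsilon=\pi_+\lambda_1$.

**Theorem A.** *For every $L$ and $h$ as above, the following hold as $\varepsilon\to0$.*

1. *We have $\liminf\lambda_2>0$. There are $A>0$, $p\in\mathbb Q$ and $q\in\mathbb N_0$ such that*
$$k_\varepsilon\sim A\,\varepsilon^{-p}|\log\varepsilon|^q\,e^{-\Gamma/\varepsilon}.$$
2. *Uniformly over initial data $\varphi$ in a set attracted to $u_-$, the variable $k_\varepsilon\tau$ converges in law and with all moments to an exponential variable of mean one. In particular $\mathbb E_\varphi\tau\sim1/k_\varepsilon$.*

Theorem A assumes nothing about degeneracy of the saddles. To state the prefactor, define
$$
D(u)=\lim_{s\to0}s^{-\dim\ker H_u}\det{}_2\big(1+G(3u^2-2+s)\big).
$$
Here $\det_2(1+B)=\det((1+B)e^{-B})$ is the Carleman–Fredholm determinant. It is defined because $G$ is Hilbert–Schmidt.

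**Theorem B.** *Suppose that $\mathcal M$ is a finite disjoint union of compact manifolds with $T_u\mathcal M=\ker H_u$. Let $m$ be their largest dimension, and let $\mathrm{vol}_m$ be $m$-dimensional volume in $L^2(\mathbb T)$. Then*

$$
k_\varepsilon\sim\frac{e^{-\Gamma/\varepsilon}}{2\pi\,(2\pi\varepsilon)^{m/2}}\int_{\mathcal M}\kappa(u)\sqrt{\frac{D(u_-)}{|D(u)|}}\;d\mathrm{vol}_m(u).
$$

We verify the hypothesis in the two classical regimes.

**Corollary C.** *Let $\varphi$ lie in the basin of attraction of $u_-$.*

1. *(Eyring–Kramers law.) If $h=0$ and $L<2\pi$, then*
$$
\mathbb E_\varphi\tau\sim2\pi\Bigg[\prod_{k\in\frac{2\pi}L\mathbb Z^3}\frac{\big||k|^2-1\big|}{|k|^2+2}\,e^{3/(|k|^2+1)}\Bigg]^{1/2}e^{L^3/4\varepsilon}.
$$
2. *(Langer's formula.) If $h>0$ and $L\ge L_0(h)$, then $\mathcal M$ consists of the translates of a single critical droplet $u$, and*
$$
\frac1{\mathbb E_\varphi\tau}\sim L^3\,\frac{\kappa(u)}{2\pi}\left(\frac{\|\nabla u\|_{L^2}^2}{6\pi\varepsilon}\right)^{3/2}\sqrt{\frac{D(u_-)}{|D(u)|}}\;e^{-\Gamma/\varepsilon}.
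$$

The second formula is the renormalised form of the rate predicted in [La]. Throughout, $L$ is fixed as $\varepsilon\to0$, and we do not quantify the $o(1)$ errors.

### Method

We observe finitely many Fourier modes of the field through Gaussian noise. Conditionally on the observation, the field satisfies a Poincaré inequality with an almost optimal constant, uniformly in the cutoff (§3). The main new estimate is Lemma 3, a high-frequency covariance bound valid for all external fields. It follows that the low spectrum is close to that of the finite-dimensional law of the observation (§4). We compute that law up to a factor $1+o(1)$ (§5) and find its spectral gap (§6). Monotonicity then gives hitting times from deterministic data (§7).

The use of the Ding–Song–Sun inequality along a flow of masses comes from [BD]. The variance decomposition in §4 is in the spirit of [GOVW].

## 2. Results used

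We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. Gradients are taken in $L^2$.

### Lattice approximation

Let $\mathbb T_N$ be the lattice of mesh $L2^{-N}$. Integrals over it are Riemann sums, and kernels are taken with respect to these sums. Let $G_N$ and $S_N$ be the nearest-neighbour versions of $G$ and $S$. Put

$$
\nu_N\propto\exp\Big(-\tfrac1\varepsilon\big[S_N(\varphi)-\tfrac12(3\varepsilon G_N(0)-\varepsilon^2b_N)|\varphi|^2\big]\Big)d\varphi,\qquad b_N=6\textstyle\int G_N^3+O(1).
$$

The $O(1)$ term matches the finite part of $b_\ell$ and does not depend on $\varepsilon$. Let $\Phi^N$ be the stationary diffusion with Dirichlet form $\varepsilon\int|\nabla F|^2d\nu_N$.

**(F1)** [HM, ZZ, GH; see also CGW, §6.] For fixed $\varepsilon$, $\nu_N\to\nu$, and each Fourier coefficient has moments bounded uniformly in $N$. If $\Phi^N$ is driven by the cell averages of $\xi$, the initial data can be coupled so that each Fourier coefficient of $\Phi^N_t$ converges in probability to that of the stationary solution $\Phi_t$.

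The references take $h=0$. A constant $h$ is added by the Girsanov argument in Lemma 7 below. The exponential moments needed for this follow from (2), which bounds the variance under every tilt.

### Correlation inequalities

For $t\ge0$ and $f:\mathbb T_N\to\mathbb R$, let
$$\nu^{t,f}\propto e^{(-t|\varphi|^2/2+\langle f-h,\varphi\rangle)/\varepsilon}\,\nu_N .$$
Write its covariance as $\varepsilon C^{t,f}$. Put $C^t=C^{t,0}$, which is a convolution kernel, and $\chi_t=\int C^t$.

**(F2)** The measures $\nu^{t,f}$ satisfy the FKG inequality. At zero field, the two-point function decreases with the mass (Griffiths), and $0\le\widehat{C^t}(k)\le c|k|^{-2}$ for $k\ne0$ [FSS]. The Ding–Song–Sun inequality ([DSS]; for $\varphi^4$ see [BD, §2]) says that for every $f$,

$$
0\le C^{t,f}(x,x')\le C^t(x-x').\tag{2}
$$

In particular $\|C^{t,f}\|\le\chi_t$ in operator norm.

**(F3)** [BFS, (5.12)–(5.13).] On a lattice torus, let $g$ be the kernel of $(1-\Delta)^{-1}$ and $b=\int g^3$. Let $s$ be the two-point function for the action
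$$\int\tfrac12|\nabla\psi|^2+\tfrac\lambda4\psi^4+\tfrac12\big(1-3\lambda g(0)+6\lambda^2b\big)\psi^2 .$$
Then
$$
s-g=-3\lambda\,(s-g)(0)\,g*s+6\lambda^2\,g*(s^3-b\delta_0)*s-R,\qquad0\le R\le54\lambda^3\,g*\big(s\,(s^2*s^2)\big)*s .
$$

### Solution theory

Put $\sigma=\sqrt\varepsilon$ and $\gamma=1/100$, and add a bounded forcing $f$ to (1). Let $X=\lim X_\ell$. Let $X_j$ solve $(\partial_t-\Delta+1)X_j={:}X^j{:}$, and put $\theta=3\sigma^2X_2$. We start all auxiliary linear equations at time $-1$, to avoid an initial layer at time $0$.

**(F4)** [JP, §2 and the appendix.] The solution is $\Phi=\sigma X+r+e^{-\theta}v$, where

$$
(\partial_t-\Delta+1)v=-2\nabla\theta\cdot\nabla v-e^{-2\theta}v^3+Z_2v^2+Z_1v+Z_0+e^\theta(2\Phi+h+f).\tag{3}
$$

The coefficients are explicit in finitely many renormalised Wiener chaos variables, and do not depend on $f$ or $\Phi_0$.

The formulas in [JP] have fixed noise strength. A variable built from $j$ noises acquires a factor $\sigma^j$, and the last term of (3) is our additional drift multiplied by $e^\theta$. This gives $r=-\sigma^3X_3+O(\sigma^5)$, $Z_2=-3e^{-\theta}(\sigma X+r)$, $Z_1=-\theta+O(\sigma^4)$ and $Z_0=O(\sigma^7)$.

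Thus, for each $T$, there is a random variable $\mathcal N\ge1$ that has all moments and does not depend on $\sigma$, such that on $\{\sigma\mathcal N\le1\}$ and uniformly on $[0,T]$,

$$
\begin{gathered}
\|X\|_{\mathcal C^{-1/2-\gamma}}\le\mathcal N,\qquad\|X_2\|_{\mathcal C^{1-\gamma}}\le\mathcal N^2,\\
\|r\|_{\mathcal C^{1/2-\gamma}}+\|(Z_2+3\sigma X,\;Z_1+\theta,\;Z_0)\|_{\mathcal C^{-1/2-\gamma}}\le C(\sigma\mathcal N)^3 .
\end{gathered}\tag{4}
$$

All products in (3) are classical. For data in $E$ it is solved by Picard iteration in the norm
$$\sup_t\big(\|v\|_E+t^{\alpha/2}\|v\|_\infty+t^{(\alpha+1+2\gamma)/2}\|v\|_{\mathcal C^{1+2\gamma}}\big).$$
The worst time singularity, $t^{-3\alpha/2}$, is integrable. The Picard map is smooth, so the solution depends smoothly on the data and coefficients. The dependence is Lipschitz on families of solutions that are bounded in this norm. These facts persist if $f$ is an affine function of finitely many Fourier modes of $\Phi$.

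For a given $f$, approximation by smooth coefficients gives the comparison principle for (3), and hence for $\Phi$.

## 3. A Poincaré inequality uniform in the cutoff

In this section $\varepsilon\le\varepsilon_0$ and $t\ge4$. Constants do not depend on $N,\varepsilon,t,f$, or on the parameters $\Lambda,K$ introduced below.

**Lemma 1.** $\chi_t\le t^{-1}+ct^{-3/2}$.

*Proof.* We follow [BFS], keeping track of uniformity. In (F3), take any mesh and any side length at least $L$. Then $\|g\|_p\le c_p$ for $1\le p<3$, and
$$\int g(z)^3\,\|g(\cdot-z)-g\|_{L^1\cap L^2}\,dz\le c .$$
For mesh at most $1$, these follow from $g(z)\le ce^{-|z|/c}/(|z|+\text{mesh})$ and $\|g(\cdot-z)-g\|_{L^1\cap L^2}\le c|z|^{1/2}$. For larger mesh, they follow from $\|g\|_\infty\le\|g\|_1=1$.

Let $x=\|s-g\|_{L^1\cap L^\infty}$. If $x\le1$, then $\|g*s\|_{L^1\cap L^\infty}$ and $\|s^3-g^3\|_1$ are bounded. So is $\|s(s^2*s^2)\|_1\le\|s\|_{5/2}^5$. Thus (F3) gives $x\le c\lambda x+c\lambda^2$ for $\lambda\le1$. By continuity in $\lambda$, we get $x\le2c\lambda^2$ for all small $\lambda$.

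Now rescale space by $m\ge1$. The model with coupling $\varepsilon$, mass $m$, and counterterms computed at mass $m$ becomes the model (F3) with $\lambda=\varepsilon/m$. Its susceptibility is therefore at most $m^{-2}(1+cm^{-2})$.

We have $G_N(0)-(m^2-\Delta)^{-1}(0,0)\le cm$, and the integral of the cubed Green function decreases with $m$. Take $m^2=t-\sqrt t$. For small $\varepsilon$, the law of $\varphi/\sigma$ under $\nu^{t,0}$ then has a larger quadratic coefficient than this model. Griffiths' inequality finishes the proof. ∎

For the next two lemmas, sample $\varphi$ from $\nu^{t,f}$ and observe $Y_s=s\varphi+\sigma W_s$, where $W$ is an independent standard Brownian motion in $L^2(\mathbb T_N)$. Given the observations up to time $s$, the law of $\varphi$ is $\nu^{t+s,f+Y_s}$.

**Lemma 2.** $\operatorname{Var}_{\nu^{t,f}}F\le\frac\varepsilon t(1+ct^{-1/2})\int|\nabla F|^2d\nu^{t,f}$.

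*Proof.* This is stochastic localisation, as in [CE]. Let $V(s)$ be the expected conditional variance of $F$ at time $s$. The filtering equation, Cauchy–Schwarz and (2) give
$$V'(s)=-\varepsilon^{-1}\mathbb E|\operatorname{Cov}_s(F,\varphi)|^2\ge-\chi_{t+s}V(s).$$
By Lemma 1, $V(0)\le\frac{t+s}te^{2c/\sqrt t}V(s)$.

At fixed $N$ and for large $s$, the conditional measures are uniformly log-concave. Hence $V(s)\le\varepsilon(t+s-c_N)^{-1}\int|\nabla F|^2d\nu^{t,f}$. Let $s\to\infty$. ∎

Let $P$ be the projection onto the Fourier modes $|k|\le\Lambda$, where $\Lambda\ge1$, and let $Q=1-P$. For large $N$ we identify $\operatorname{Ran}P$ with a fixed Euclidean space $\mathbb R^n$ of trigonometric polynomials.

**Lemma 3.** *For every $f$, $\|QC^{t,f}\|\le c\Lambda^{-2/5}$.*

A pointwise bound such as (2) does not by itself control oscillations. We show that $C^{t,f}$ is almost invariant under a smoothing convolution.

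*Proof.* Write $C=C^{t,f}$. Fix $s\ge1$, and let $R=sC^{t+s}$ and $F(\varphi)=\mathbb E\big[\mathbb E[\varphi\mid Y_s]\,\big|\,\varphi\big]$. The conditional covariance formula gives
$$
C(x,x')=\mathbb E\,C^{t+s,f+Y_s}(x,x')+\varepsilon^{-1}\operatorname{Cov}(F_x,\varphi_{x'}).
$$

The Jacobian of $F$ is an average of the kernels $sC^{t+s,f+Y_s}$. By (2), each coordinate of $R\varphi-F(\varphi)$ is therefore increasing in $\varphi$. By FKG it is nonnegatively correlated with $\varphi_{x'}$. Applying (2) also to the first term, we find that
$$
B:=C^{t+s}+RC-C
$$
has a nonnegative kernel.

By Lemma 1, its column integrals are small:
$$
\int B(x,x')\,dx=\chi_{t+s}+(s\chi_{t+s}-1)\int C(x,x')\,dx\le cs^{-1/2}.
$$
Its row integrals are at most $\chi_{t+s}+s\chi_{t+s}\chi_t\le c$. Schur's test gives $\|B\|\le cs^{-1/4}$.

The infrared bound in (F2) gives $\|QR\|\le cs\Lambda^{-2}$. Since $C=C^{t+s}+RC-B$, we obtain $\|QC\|\le c(s^{-1/4}+s\Lambda^{-2})$. Take $s=\Lambda^{8/5}$. ∎

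From now on $K\ge4$. We choose $\Lambda=\Lambda(K)\ge\sqrt K$ so large that $K\|QC^{K,f}\|\le K^{-1/2}$ for all $f$.

Sample $\varphi$ from $\nu$, and let
$$y=P\varphi+\sqrt{\varepsilon/K}\,\zeta,$$
where $\zeta$ is an independent standard Gaussian vector in $\mathbb R^n$. Let $\rho$ be the law of $y$. The conditional law of $\varphi$ is
$$
\mu_y\propto e^{-K|P\varphi-y|^2/2\varepsilon}\,\nu .
$$
Denote its mean by $\bar\varphi_y$. Define $\rho_N$ and $\mu_{y,N}$ in the same way from $\nu_N$.

**Proposition 4.** *There is $\vartheta\le1+cK^{-1/2}$ such that, for all $y$,*
$$
\operatorname{Var}_{\mu_{y,N}}F\le\frac{\varepsilon\vartheta}K\int|\nabla F|^2d\mu_{y,N}.\tag{5}
$$
*Moreover, for $\beta=11/20$ and $1\le j<\infty$,*
$$
\int\|\varphi-\bar\varphi_y\|_{\mathcal C^{-\beta}}^j\,d\mu_y\le c_j\sigma^j .\tag{6}
$$

*Proof.* We have $\mu_{y,N}\propto e^{K|Q\varphi|^2/2\varepsilon}\nu^{K,h+Ky}$. As in [BB], write the exponential as a Gaussian integral. This gives
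$$\mu_{y,N}=\int_{\operatorname{Ran}Q}\nu^{K,h+Ky+Kz}\,\omega(dz).$$
The Hessian of $-\varepsilon\log\omega$ is $K-K^2QC^{K,h+Ky+Kz}Q\ge K(1-K^{-1/2})$.

Let $g(z)$ and $\operatorname{Var}_zF$ be the conditional mean and variance of $F$. Then $\nabla g=\frac K\varepsilon\operatorname{Cov}_z(F,Q\varphi)$, so $|\nabla g|^2\le\varepsilon^{-1}K^{1/2}\operatorname{Var}_zF$. The Poincaré inequality for the uniformly log-concave measure $\omega$ gives
$$
\operatorname{Var}_{\mu_{y,N}}F=\int\operatorname{Var}_zF\,d\omega+\operatorname{Var}_\omega g\le(1-K^{-1/2})^{-1}\int\operatorname{Var}_zF\,d\omega .
$$
Lemma 2 now gives (5).

The last display also holds for every linear tilt of $\mu_{y,N}$. By (2), if $w\ge0$, then $\langle\varphi,w\rangle$ has variance at most $2\varepsilon\langle w,C^Kw\rangle$ under every tilt. It is therefore sub-Gaussian with that variance parameter.

Take $w$ to be a heat kernel, use $\widehat{C^K}(k)\le c/(1+|k|^2)$, and let $N\to\infty$. Under $\mu_y$, the variable $e^{t\Delta}(\varphi-\bar\varphi_y)(x)$ is sub-Gaussian with variance parameter $c\varepsilon t^{-1/2}$ for $t\le1$. Besov embedding gives (6), since $\beta>1/2$. ∎

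## 4. Reduction to finite dimension

Let $\mathcal E$ be the Dirichlet form of the semigroup $\mathsf P_t$ of (1). Let $\lambda_j^\rho$ be the min–max values of $\mathcal E_\rho(g)=\varepsilon\int|\nabla g|^2d\rho$ on $L^2(\rho)$.

**Proposition 5.** *For $j\ge1$,*
$$
\frac1{\lambda_j^\rho}-\frac1K\le\frac1{\lambda_j}\le\frac{\vartheta^2}{\lambda_j^\rho}+\frac\vartheta K .
$$

*Proof.* Put $TF(y)=\int F\,d\mu_y$. Its adjoint is $T^*g(\varphi)=\mathbb E\,g(P\varphi+\sqrt{\varepsilon/K}\zeta)$. We claim that

$$
\mathcal E_\rho(TF)\le\vartheta^2\mathcal E(F),\qquad\|F\|^2\le\|TF\|^2+\tfrac\vartheta K\mathcal E(F),\tag{7}
$$
$$
\mathcal E(T^*g)\le\mathcal E_\rho(g),\qquad\|g\|^2\le\|T^*g\|^2+\tfrac1K\mathcal E_\rho(g).\tag{8}
$$

On the lattice, (7) follows from (5) and the identity $\nabla TF=\frac K\varepsilon\operatorname{Cov}_{\mu_{y,N}}(F,P\varphi)$. Here (5) is applied both to $F$ and to linear functions. The inequalities (8) follow from Jensen's inequality and the Gaussian Poincaré inequality.

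We now pass to the limit. For a bounded continuous cylinder function $F$, (F1) gives $\langle F,\mathsf P^N_tF\rangle\to\langle F,\mathsf P_tF\rangle$. Since $\mathcal E(F)=\sup_tt^{-1}\langle F,F-\mathsf P_tF\rangle$, we get $\mathcal E(F)\le\liminf\mathcal E_N(F)$. This proves (8) for $g\in C_c^\infty$, which is a form core.

For (7), put $F_N=\mathsf P^N_tF$ with $t>0$. Then $\|F_N\|\to\|\mathsf P_tF\|$. Also $\mathcal E_N(F_N)\to\mathcal E(\mathsf P_tF)$, because these are, up to sign, the derivatives at $2t$ of the convergent convex functions above.

The densities of $\rho_N$ converge locally uniformly to the positive density of $\rho$. The functions $T_NF_N$ are uniformly bounded, and bounded in $H^1_{\rm loc}$. For $g\in C_c^\infty$,
$$\int g\,T_NF_N\,d\rho_N=\mathbb E\big[T^*g(\Phi^N_0)F(\Phi^N_t)\big]\to\int g\,T\mathsf P_tF\,d\rho .$$
So $T_NF_N\to T\mathsf P_tF$ weakly in $H^1_{\rm loc}$. By Rellich's theorem and tightness, the $L^2$ norms converge too. Hence (7) holds for the functions $\mathsf P_tF$. These are dense in the form domain, so (7) holds on all of it.

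Finally, suppose that $\mathcal E\le\lambda\|\cdot\|^2$ on a space of dimension $j+1$, with $\lambda<K/\vartheta$. By (7), $T$ is injective on this space, and $\lambda_j^\rho\le\vartheta^2\lambda/(1-\vartheta\lambda/K)$. This gives the upper bound, which is trivial if $\lambda_j\ge K/\vartheta$. The lower bound follows from (8) in the same way. ∎

## 5. The law of the observation

From here on $K$ is fixed, and constants may depend on it. Write $\rho=e^{-U_\varepsilon/\varepsilon}dy$. Differentiation gives
$$
\nabla U_\varepsilon(y)=K(y-P\bar\varphi_y).\tag{9}
$$
So it suffices to compute $\bar\varphi_y$ up to $o(\varepsilon)$. We do this using the dynamics.

The first lemma is a form of "coming down from infinity" [MW, MoW] that includes a forcing.

**Lemma 6.** *On $\{\sigma\mathcal N\le1\}$, every solution of (3) satisfies, for $0\le s<t\le T$,*
$$\|v(t)\|_\infty\le C\big(1+(t-s)^{-1/2}+\|f\|_{L^\infty([s,t]\times\mathbb T)}^{1/3}\big).$$

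*Proof.* Absorb $e^\theta(2\Phi+h)$ and the mass term into $Z_1$ and $Z_0$. Start (3) from the constant $\pm R$ at a time $t_0$, and put $w(t,x)=R^{-1}v(t_0+R^{-2}t,R^{-1}x)$.

Then $w$ solves $\partial_tw=\Delta w-aw^3$ plus perturbation terms, where $a_0\le a\le1/a_0$ for some $a_0>0$. The perturbation has a drift of size $O(R^{-1+\gamma})$ in $\mathcal C^{-\gamma}(\mathbb R^3)$, lower-order coefficients of size $O(R^{-1/2+\gamma})$ in $\mathcal C^{-1/2-\gamma}(\mathbb R^3)$, and a forcing bounded by $CR^{-3}\|f\|_\infty$.

Without the perturbation, $|w|\le(1+2a_0t)^{-1/2}$, which equals $1/3$ at $T_0=4/a_0$. The Picard estimates do not depend on the spatial period. So if $R\ge R_*:=C(1+\|f\|_\infty^{1/3})$, then $|w|\le2$ on $[0,T_0]$ and $|w(T_0)|\le\frac12$.

By comparison, a bound $\|v\|_\infty\le R$ with $R\ge R_*$ improves to $R/2$ after time $T_0R^{-2}$, and $\|v\|_\infty\le2R$ in between. Summing these times over dyadic $R$ proves the lemma. ∎

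**Lemma 7.** *The measure $\mu_y$ is invariant for (1) with the forcing $f=K(y-P\Phi)$.*

*Proof.* On the lattice this holds because the forced equation is the Langevin equation of $\mu_{y,N}$. Its stationary law on $[0,1]$ has density
$$
\frac{d\mu_{y,N}}{d\nu_N}(\Phi^N_0)\exp\Big(\frac1{\sqrt{2\varepsilon}}\int_0^1\langle f^N,dW^N\rangle-\frac1{4\varepsilon}\int_0^1|f^N|^2dt\Big)
$$
with respect to the unforced stationary law. Here $W^N$ is the driving Brownian motion and $f^N=K(y-P\Phi^N)$.

By (F1), these densities converge in probability. Their relative entropies equal $\mathrm{Ent}(\mu_{y,N}|\nu_N)+\frac{K^2}{4\varepsilon}\int|y-P\varphi|^2d\mu_{y,N}$, which is bounded in $N$. So they converge in $L^1$.

Under the limiting measure, each $\Phi_t$ has law $\mu_y$, and $\tilde\xi=\xi-f/\sqrt{2\varepsilon}$ is a white noise independent of $\Phi_0$. Equation (1) with noise $\xi_\ell$ is the equation with noise $\tilde\xi_\ell$ and mollified forcing $f_\ell$. Let $\ell\to0$ and use continuity of (3) in its coefficients and forcing. ∎

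Define
$$
U(y)=\min_u\Big(S(u)+\tfrac K2|Pu-y|^2\Big).
$$
Since $H_u+KP\ge1$, the minimiser $u_y$ is unique. It is smooth in $x$, and it is analytic in $y$ by the implicit function theorem. Also $\nabla U=K(y-Pu_y)$. Put
$$
U_1(y)=\tfrac12\log\det{}_2\big(1+G(3u_y^2-2+KP)\big).
$$

**Proposition 8.** *As $\varepsilon\to0$, locally uniformly in $y$, the measure $\mu_y$ concentrates at $u_y$ in $E$, and*
$$
\rho(dy)=(1+o(1))\,Z_\varepsilon^{-1}e^{-U(y)/\varepsilon-U_1(y)}\,dy\tag{10}
$$
*for some constant $Z_\varepsilon$. Moreover, $y\cdot\nabla U_\varepsilon\ge K|y|^2/2$ outside a ball that does not depend on $\varepsilon$.*

*Proof.* Let $\Phi$ be the stationary process of Lemma 7.

*Step 1: a global bound.* On $\{\sigma\mathcal N\le1\}$ we have $\|f\|_\infty\le C(1+|y|+\|v\|_\infty)$. The quantity $a=\sup_{t\le1}\sqrt t\,\|v(t)\|_\infty$ is finite. Lemma 6 with $s=t/2$ gives $a\le C(1+|y|^{1/3}+a^{1/3})$.

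Hence $\|\Phi_1\|_{\mathcal C^{-\beta}}\le C(1+|y|^{1/3})$ with probability at least $\frac12$. By (6), $\bar\varphi_y$ satisfies the same bound. With (9), this proves the last assertion.

*Step 2: concentration.* To get local uniformity, we argue along sequences with $\varepsilon\to0$ and $y$ convergent. Write $u=u_y$ and $H=H_u+KP$.

By Step 1, $\bar\varphi_y$ is precompact in $E$. Along a subsequence where it converges, (6) shows that each $\Phi_t$ converges in probability to the same limit. By continuity of (3), this limit is an equilibrium of the deterministic forced equation. That equation has only one equilibrium. Hence $d:=\|\bar\varphi_y-u\|_E\to0$.

*Step 3: expansion.* Write $\Phi_0=u+\sigma\psi$ and $\Xi=\mathcal N+\|\psi\|_E$. Apply Taylor's theorem to the solution map of (3), using (4). On the event $\{\sigma\Xi\le c\}$,
$$
\|\Phi_1-u-\sigma\Psi_1(1)-\sigma^2\Psi_2(1)\|_E\le C(\sigma\Xi)^3 .\tag{11}
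$$
The coefficients are continuous in $(\psi,X,X_2)$ and satisfy $\|\Psi_i(1)\|_E\le C\Xi^i$.

For mollified noise, we identify them by differentiating the forced equation (1) in $\sigma$:
$$
(\partial_t+H)\Psi_1=\sqrt2\,\xi,\quad\Psi_1(0)=\psi;\qquad(\partial_t+H)\Psi_2=-3u\,{:}\Psi_1^2{:},\quad\Psi_2(0)=0 .
$$
Here ${:}\Psi_1^2{:}={:}X^2{:}+2X(\Psi_1-X)+(\Psi_1-X)^2$. These formulas are continuous in $(\psi,X,{:}X^2{:})$, so they persist as $\ell\to0$.

By (6), $\sigma\Xi=d+O(\sigma)$ in every $L^j$. The complement of $\{\sigma\Xi\le c\}$ therefore has probability $O(\sigma^j)$ for every $j$. Take expectations in (11), using Cauchy–Schwarz on that complement. Since $\mathbb E\Phi_1=\bar\varphi_y$,
$$
(1-e^{-H})(\bar\varphi_y-u)=\sigma^2\,\mathbb E\Psi_2(1)+O(\sigma^3+d^3).\tag{12}
$$
The operator $e^{-H}$ is compact on $E$ and $H\ge1$, so $1-e^{-H}$ is invertible. Hence $d=O(\sigma^2+d^2)$, and so $d=O(\sigma^2)$.

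*Step 4: the limit.* By (6) and Step 3, $\psi$ is tight in $E$ and has bounded moments. By (11) and stationarity, any limit law of $\psi$ is invariant under the time-one transition of the linear equation for $\Psi_1$. It is therefore the centred Gaussian law with covariance $H^{-1}$.

For that law, $\mathbb E\,{:}\Psi_1^2{:}=g$ at all positive times, where $g(x)=(H^{-1}-G)(x,x)$. This kernel is continuous, because $H^{-1}-G=-G(3u^2-2+KP)H^{-1}$. Thus
$$\mathbb E\Psi_2(1)=-3(1-e^{-H})H^{-1}(ug)+o(1),$$
and (12) becomes
$$
\bar\varphi_y=u-3\varepsilon H^{-1}(ug)+o(\varepsilon).
$$

On the other hand, the derivative of $u_y$ in a direction $z$ is $\dot u=KH^{-1}z$. The derivative of $U_1$ in that direction is
$$\tfrac12\operatorname{Tr}\big[(H^{-1}-G)\,6u\dot u\big]=3K\langle H^{-1}(ug),z\rangle .$$
So (9) gives $\nabla U_\varepsilon=\nabla U+\varepsilon\nabla U_1+o(\varepsilon)$ locally uniformly. Integration gives (10). ∎

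## 6. The spectral gap

### The landscape

By the maximum principle, all critical points of $S$ lie between $u_-$ and $u_+$. By elliptic regularity they form a compact set.

The constants $u_\pm$ are nondegenerate minima. At any other critical point $u$, the operator $H_u$ has a negative eigenvalue. This is clear for $u_0$. If $u$ is not constant, some $\partial_iu$ is a sign-changing element of $\ker H_u$, whereas the ground state is positive. It follows that $S_*$ is attained and that $\mathcal M$ is compact.

The function $U$ is analytic and coercive, and $U(Pw)\le S(w)$. The map $u\mapsto Pu$ is a bijection between the critical points of $S$ and those of $U$, and it preserves their values. At a critical point,

$$
\nabla^2U=K-K^2P(H_u+KP)^{-1}P,\qquad\langle z,\nabla^2Uz\rangle=\min_w\big(\langle w,H_uw\rangle+K|Pw-z|^2\big).\tag{13}
$$

So the two Hessians have the same index, and $P$ maps $\ker H_u$ isomorphically onto $\ker\nabla^2U$.

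**Lemma 9.** *The set $\{U<S_*\}$ has exactly two components, $W_-\ni u_-$ and $W_+\ni u_+$. For $u\in\mathcal M$, the Hessian $\nabla^2U(Pu)$ has exactly one negative eigenvalue $-\kappa_K$. The two directions of its eigenvector lead into $W_-$ and $W_+$. Moreover,*
$$
\kappa(u)\le\kappa_K\le(1-K^{-1/2})^{-2}\kappa(u).\tag{14}
$$

*Proof.* Let $u\in\mathcal M$, and let $e_u>0$ be the normalised ground state of $H_u$. For small $s>0$, the deterministic flow from $u+se_u$ has energy below $S_*$ and stays above $u$. Its limit points are critical points with the same two properties, so it converges to $u_+$. Likewise, the flow from $u-se_u$ converges to $u_-$. Hence $S(u_\pm)<S_*$, and $P(u\pm se_u)$ lies in the component $W_\pm$ containing $u_\pm$.

Every component contains a local minimum of $U$, so there are no other components. If $W_-=W_+$, the mountain pass theorem would give a third critical point below $S_*$. So they are distinct.

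Each component of the cone $\{z:\langle z,\nabla^2Uz\rangle<0\}$ leads into a single one of the sets $W_\pm$. The cone contains $\pm Pe_u$, so it is disconnected. This forces the index to be one.

Taking $z=Pe_u$ in (13) gives $\kappa_K\ge\kappa$. Conversely, let $z$ be the unit eigenvector and $w$ the minimiser in (13). Since $H_u\ge KQ-1$ and the minimum is negative, $K|w-z|^2\le|w|^2$. So $|w|\le(1-K^{-1/2})^{-1}$. Finally, $\kappa_K\le\kappa|w|^2$. ∎

Near $P\mathcal M$, let $-\kappa_K(y)$ be the lowest eigenvalue of $\nabla^2U(y)$. Let $e(y)$ be its unit eigenvector, oriented towards $W_+$. Both are analytic. On $P\mathcal M$, the function $e\cdot\nabla U$ has gradient $-\kappa_Ke$. Hence
$$\Sigma=\{e\cdot\nabla U=0\}$$
is, near $P\mathcal M$, an analytic hypersurface that contains $P\mathcal M$ and is normal to $e$ along it.

We use coordinates $(z,s)\mapsto z+se(z)$ with $z\in\Sigma$. Their differential is an isometry on $P\mathcal M\times\{0\}$, and
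$$U(z+se(z))=U(z)-\tfrac12\kappa_K(z)s^2+O(|s|^3).$$
Fix a small $s_0>0$. Then fix a small relatively compact neighbourhood $\Sigma_0$ of $P\mathcal M$ in $\Sigma$. We choose it so that, for $z$ near $\overline{\Sigma_0}$, the function $U$ decreases in $|s|\le s_0$ and $z\pm s_0e(z)\in W_\pm$.

Each such segment joins $W_-$ to $W_+$, so $U(z)\ge S_*$. If $U(z)=S_*$, then $\nabla U(z)$ is orthogonal to both $\Sigma$ and $e$, so it vanishes. Thus the minimum of $U$ on $\overline{\Sigma_0}$ is $S_*$, attained exactly on $P\mathcal M$.

### The finite-dimensional eigenvalues

Let $O_\pm$ be small balls around $u_\pm$ on which $U$ is uniformly convex. Proposition 8 gives $\rho(O_\pm)\to\pi_\pm$, and hence also $\nu(B_\pm)\to\pi_\pm$. Put $\rho_-=\rho(O_-)$ and

$$
\mathrm{cap}=Z_\varepsilon^{-1}\sqrt{\frac\varepsilon{2\pi}}\int_{\Sigma_0}\sqrt{\kappa_K}\;e^{-U/\varepsilon-U_1}\,dz .\tag{15}
$$

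**Proposition 10.** *We have $\liminf\lambda_2^\rho>0$ and $\pi_+\lambda_1^\rho\sim\mathrm{cap}/\rho_-$.*

*Proof.* We combine IMS localisation with the capacity bounds of [BEGK, BBM]. On compact sets, (10) lets us replace $\rho$ by $Z_\varepsilon^{-1}e^{-U/\varepsilon}dy$ up to bounded factors.

*Step 1: localisation.* For a unit vector field $V$, integration by parts gives
$$\int(V\cdot\nabla U_\varepsilon-\varepsilon\operatorname{div}V-\varepsilon)\,g^2\,d\rho\le\mathcal E_\rho(g).$$
With $V=y/|y|$, this shows that the spectrum is discrete. It also shows that $\mathcal E_\rho(g)\ge c\|g\|^2$ for $g$ supported outside a large ball. With $U$ in place of $U_\varepsilon$ and $V$ constant, it gives the same bound for $g$ supported near a regular point of $U$.

Near a critical point other than $u_\pm$, we have $\partial_e^2U\le-c$ in some fixed direction $e$. There the same bound follows from the identity
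$$
\varepsilon\int|\partial_eg|^2e^{-U/\varepsilon}=\varepsilon\int\big|\partial_eg-\varepsilon^{-1}g\,\partial_eU\big|^2e^{-U/\varepsilon}-\int\partial_e^2U\,g^2e^{-U/\varepsilon}.
$$

Take a fixed finite partition $\sum\eta_i^2=1$ subordinate to these sets and to $O_\pm$. Then $\sum\mathcal E_\rho(\eta_ig)\le\mathcal E_\rho(g)+C\varepsilon\|g\|^2$. Hence
$$
\sum_{i\ne\pm}\|\eta_ig\|^2\le C\big(\mathcal E_\rho(g)+\varepsilon\|g\|^2\big).\tag{16}
$$
If $\int\eta_\pm g\,d\rho=0$, the Poincaré inequality on $O_\pm$ bounds the two remaining terms in the same way. So $\lambda_2^\rho\ge c$.

*Step 2: upper bound.* Choose $s_1$ so small that $U>S_*$ on the lateral boundary of the tube $\mathcal T=\Sigma_0\times(-s_1,s_1)$.

Outside $\mathcal T$, the level $S_*$ contains no critical points. So $\{U\le S_*\}\setminus\mathcal T$ is the disjoint union of the compact sets $\overline{W_\pm}\setminus\mathcal T$. For small $\delta$, the set $\{U\le S_*+\delta\}\setminus\mathcal T$ therefore splits into two corresponding compact sets $F_\pm$. The set $F_\pm$ meets $\partial\mathcal T$ only in the face $s=\pm s_1$.

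Let $g=1$ on $F_-$ and $g=0$ on $F_+$. In $\mathcal T$, let
$$
g(z,s)=\int_s^{s_1}e^{-\kappa_K(z)t^2/2\varepsilon}dt\Big/\int_{-s_1}^{s_1}e^{-\kappa_K(z)t^2/2\varepsilon}dt .
$$
Cut $g$ off between the levels $S_*+\delta/2$ and $S_*+\delta$.

Gaussian integration in $s$ shows that $\partial_sg$ contributes $(1+o(1))\,\mathrm{cap}$ to $\mathcal E_\rho(g)$. The $z$-derivatives contribute $O(\varepsilon)\,\mathrm{cap}$, and the cutoff contributes exponentially less. Also $\operatorname{Var}_\rho g\sim\rho_-(1-\rho_-)\sim\rho_-\pi_+$. This proves the upper bound.

*Step 3: lower bound.* Let $g$ be a normalised eigenfunction for $\lambda_1^\rho$, and let $g_\pm$ be its $\rho$-averages over $O_\pm$. By (16) and the Poincaré inequality on $O_\pm$,
$$\sum_\pm\rho(O_\pm)g_\pm^2\to1,\qquad\sum_\pm\rho(O_\pm)g_\pm\to0 .$$
Both for $h=0$ and for $h>0$, this implies $\rho_-(g_+-g_-)^2\to1/\pi_+$.

Take connected smooth domains $D_\pm\Subset W_\pm$ that contain $\overline{O_\pm}$ and the closed faces $s=\pm s_0$. On them $U\le S_*-c$. So Step 2 shows that $\rho_-\int_{D_\pm}|\nabla g|^2dy$ is exponentially small.

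The normalised restriction of $\rho$ to $O_\pm$ has Lebesgue density $O(\varepsilon^{-n/2})$. The unweighted Poincaré and trace inequalities on $D_\pm$ then show that
$$\rho_-\int_{\Sigma_0}|g(z,\pm s_0)-g_\pm|^2\,dz$$
is exponentially small.

Let $w(z,s)$ be the density of $\rho$ in the coordinates $(z,s)$. By Cauchy–Schwarz,
$$
\lambda_1^\rho\ge\varepsilon\int_{\Sigma_0}\big(g(z,s_0)-g(z,-s_0)\big)^2\Big(\int_{-s_0}^{s_0}\frac{ds}{w(z,s)}\Big)^{-1}dz .
$$
By Laplace's method in $s$, the measure $\varepsilon(\int ds/w)^{-1}dz$ has total mass $(1+o(1))\,\mathrm{cap}$. After normalisation, its density is bounded by a power of $1/\varepsilon$. We may therefore replace $g(z,\pm s_0)$ by $g_\pm$. This gives $\lambda_1^\rho\ge(1-o(1))\,\mathrm{cap}/(\rho_-\pi_+)$. ∎

### Proof of Theorem A(1)

Propositions 5 and 10 give $\liminf\lambda_2>0$ and
$$
\vartheta^{-2}-o(1)\le\frac{k_\varepsilon}{\mathrm{cap}/\rho_-}\le1+o(1).\tag{17}
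$$

We use a classical consequence of resolution of singularities (see [Wa]). Let $F\ge0$ be real analytic with a nonempty compact zero set. Let $a\ge0$ be smooth, compactly supported, and positive on that set. Then $\int ae^{-F/\varepsilon}\sim c\,\varepsilon^{p'}|\log\varepsilon|^q$ for some $c>0$, $p'\in\mathbb Q$ and $q\in\mathbb N_0$.

Apply this to (15), and apply Laplace's method to $\rho_-$. We get
$$\mathrm{cap}/\rho_-\sim A_K\,\varepsilon^{-p}|\log\varepsilon|^qe^{-\Gamma/\varepsilon}.$$
By (17), $p$ and $q$ do not depend on $K$. The upper and lower limits of $k_\varepsilon\varepsilon^p|\log\varepsilon|^{-q}e^{\Gamma/\varepsilon}$ are positive and finite, and their ratio is at most $\vartheta^2$. They do not depend on $K$, and $\vartheta\to1$ as $K\to\infty$. So they are equal. ∎

### Proof of Theorem B

Write $\det'$ for the product of the nonzero eigenvalues. Laplace's method along the manifold $P\mathcal M$ gives
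$$
\frac{\mathrm{cap}}{\rho_-}\sim\frac{e^{-\Gamma/\varepsilon}}{2\pi(2\pi\varepsilon)^{m/2}}\;\frac{\int_{P\mathcal M}\kappa_K\,|\det'\nabla^2U|^{-1/2}e^{-U_1}\,d\mathrm{vol}_m}{(\det\nabla^2U(u_-))^{-1/2}e^{-U_1(u_-)}} .\tag{18}
$$

At a critical point $u$, put $V=3u^2-2$ and $B_s=K-K^2P(H_u+s+KP)^{-1}P$, acting on $\mathbb R^n$. The formula for finite-rank perturbations of $\det_2$ gives
$$
\det B_s\cdot\det{}_2\big(1+G(V+s+KP)\big)=c_K\det{}_2\big(1+G(V+s)\big),
$$
where $c_K=K^ne^{-K\operatorname{Tr}GP}$ does not depend on $u$.

For $w\in\ker H_u$, the derivative of $\langle Pw,B_sPw\rangle$ at $s=0$ is $|w|^2$. The product of the small eigenvalues of $B_s$ is therefore asymptotic to $s^{\dim\ker H_u}J^{-2}$, where $J$ is the Jacobian of $P$ on $\ker H_u$. Letting $s\to0$ gives
$$
\det{}'\nabla^2U\cdot e^{2U_1}=c_KJ^2D(u).
$$

Substitute this into (18). The constant $c_K$ cancels, and $J$ cancels in the change of variables from $P\mathcal M$ to $\mathcal M$. We obtain the stated formula with $\kappa_K$ in place of $\kappa$. Now use (14) and (17), and let $K\to\infty$. ∎

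## 7. Transition times

For $i,j\in\{-,+\}$, put $p_{ij}(t)=\pi_j+e^{-t}(\delta_{ij}-\pi_j)$.

**Proposition 11.** *If $\mathcal I$ is attracted to $u_i$, then*
$$
\sup_{\varphi\in\mathcal I}\;\sup_{s\ge\varepsilon^{-3}}\big|\mathbb P_\varphi(\Phi_s\in B_j)-p_{ij}(\lambda_1s)\big|\to0 .\tag{19}
$$
*Moreover, $\inf_{\varphi\in E}\mathbb P_\varphi(\Phi_{1/\lambda_1}\in B_+)\ge p_{-+}(1)-o(1)$.*

*Proof.* We use the following consequence of (4) and the stability of (3). Fix a time $T>0$, a bounded set of initial data, and a tolerance. Outside an event of probability $O(\varepsilon^j)$ for every $j$, the deterministic solution at time $T$ approximates $v(T)$ in $L^\infty$ and $\Phi_T$ in $E$ within that tolerance.

*Step 1: special initial laws.* Let $a\ne u_0$ be a constant, and let $u_i$ be the minimum that attracts it. Take $y=a+(a^3-a-h)/K$, so that $u_y=a$. Start the unforced equation from $\mu_y$, which concentrates at $a$.

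Since $\nu(B_-\cup B_+)\to1$, the density $\varrho_0=d\mu_y/d\nu$ is at most $e^{C/\varepsilon}$. Put $\varrho_s=\mathsf P_s\varrho_0$. Since $\lambda_2\ge c$, the spectral theorem gives, uniformly for $s\ge T_\varepsilon\ge\varepsilon^{-2}$,
$$
\varrho_s=1+e^{-\lambda_1(s-T_\varepsilon)}(\varrho_{T_\varepsilon}-1)+o(1)\quad\text{in }L^2(\nu).
$$

There is a fixed time in which the deterministic flow maps $B_i\cup\{a\}$ into the ball of half the radius around $u_i$. Iterate the approximation above $O(\varepsilon^{-2})$ times. This gives $T_\varepsilon\in[\varepsilon^{-2},2\varepsilon^{-2}]$ with $\mathbb P(\Phi_{T_\varepsilon}\in B_i)\to1$.

Since $\lambda_1T_\varepsilon\to0$ and $\nu(B_j)\to\pi_j$, the estimate (19) holds for this initial law, for all $s\ge2\varepsilon^{-2}$.

*Step 2: comparison.* Choose constants $a_1<u_i<a_2$, both attracted to $u_i$. Choose $T$ and $\eta>0$ such that $a_1+\eta<v(T)<a_2-\eta$ for all $\varphi\in\mathcal I$, with probability tending to one.

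At time $T-t_0$, start two further solutions $\Phi^1,\Phi^2$ with the same noise. Their initial laws are those of Step 1 for $a_1,a_2$, sampled independently of the noise. Take $t_0>0$ so small that the deterministic solutions from $a_1,a_2$ move by less than $\eta/2$ in time $t_0$.

The three solutions share the same $X,r,\theta$, so they are ordered exactly when their $v$-components are. Hence, with probability tending to one, $\Phi^1\le\Phi\le\Phi^2$ at time $T$. By comparison, this order persists at all later times.

Fix $s\ge\varepsilon^{-3}$. By Step 1, both $\Phi^1_s$ and $\Phi^2_s$ lie in $B_-\cup B_+$ with probability $1-o(1)$. They have the same probability of lying in $B_+$, up to $o(1)$. Their order excludes the case $\Phi^1_s\in B_+$, $\Phi^2_s\in B_-$. So they lie in the same ball with probability $1-o(1)$.

The heat kernel is positive, so a ball in $E$ contains every element lying between two of its elements. Thus $\Phi_s$ lies in that ball too. All errors are uniform in $s$ and $\varphi$, which proves (19).

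*Step 3: arbitrary data.* By Lemma 6, $\|v(1)\|_\infty\le C$ for all $\varphi\in E$, with probability tending to one. Repeat Step 2 with $T=1$ and $a_2=-a_1$ large. Up to an event of probability $o(1)$, the event $\Phi^1_s\in B_+$ forces $\Phi^2_s\in B_+$, and hence $\Phi_s\in B_+$. Take $s=1/\lambda_1$. ∎

### Proof of Theorem A(2)

Let $\mathcal I$ be attracted to $u_-$, and let $\varphi\in\mathcal I\cup B_-$. For $t>0$, put $w=\mathbb P_\varphi(\tau\le t/\lambda_1)$.

By (19), $w\ge p_{-+}(t)-o(1)$. For an upper bound, apply the strong Markov property at $\tau$ and look at the process at time $t/\lambda_1+\varepsilon^{-3}$. Since $B_+$ is attracted to $u_+$, (19) gives
$$w\,\big(p_{++}(t)-o(1)\big)\le p_{-+}(t)+o(1).$$
Thus $w=\pi_+t+O(t^2)+o(1)$, uniformly in $\varphi$.

On the event $\tau>t/\lambda_1$, the process lies in $B_-$ at time $t/\lambda_1$, except with probability $o(1)$. For each fixed integer $j$, the Markov property therefore gives
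$$
\mathbb P_\varphi(\lambda_1\tau>t)=\big(1-\pi_+t/j+O(t^2/j^2)\big)^j+o(1).
$$
Let $\varepsilon\to0$ and then $j\to\infty$. The limit is $e^{-\pi_+t}$.

The last assertion of Proposition 11 gives $\sup_\varphi\mathbb P_\varphi(\lambda_1\tau>j)\le(1-c)^j$. So all moments converge. ∎

## 8. Proof of Corollary C

**Part 1.** If $L<2\pi$, then $H_u$ is positive on functions of mean zero. At a critical point $\partial_iu\in\ker H_u$, so $u$ is constant. Thus $\mathcal M=\{0\}$, $m=0$, $\kappa=1$ and $\Gamma=L^3/4$. In the Fourier basis, $|D(0)|/D(-1)$ is the stated product.

**Part 2.** We use two facts about the equation $\Delta w+w-w^3+h=0$ on $\mathbb R^3$, with $h>0$.

* *Every bounded stable solution is one of the constants $u_\pm$.* This follows from the Liouville theorem of [LWWW]. Its hypotheses hold because the zeros of the nonlinearity are simple and there is no nonconstant bounded stable solution in one dimension. Such a solution would have to be a heteroclinic orbit between wells of equal depth.
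* *A solution $w>u_-$ that tends to $u_-$ at infinity is unique up to translation, and $\ker H_w=\operatorname{span}(\partial_iw)$* [GNN, LR]. Indeed, $z=w-u_-$ solves the double-power equation $\Delta z-(3u_-^2-1)z+3|u_-|z^2-z^3=0$.

Let $L_j\to\infty$, and let $u_j$ belong to the corresponding sets $\mathcal M$. By Lemma 9, $u_j$ has Morse index one. Integrating its equation shows that $u_j$ takes the value $u_0$, say at the origin. A subsequence converges locally smoothly to a solution $w$ with $w(0)=u_0$. By the first fact, $w$ is unstable on some ball.

Since the index is one, any limit of $u_j$ recentred at points whose distance from the origin diverges must be stable. It is therefore $u_+$ or $u_-$. The complement of a large ball is connected, so $u_j$ is uniformly close there to a single constant $u_\infty\in\{u_\pm\}$. The maximum principle then gives exponential decay of $u_j-u_\infty$, uniformly in $j$.

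Let $W(u)=\frac14u^4-\frac12u^2-hu$. Pohozaev's identity gives
$$\int\big(W(w)-W(u_\infty)\big)=-\tfrac16\int|\nabla w|^2<0 .$$
Since $u_+$ is the global minimum of $W$, we must have $u_\infty=u_-$. So $w$ is the solution described in the second fact.

Now let $V_j$ be uniformly bounded potentials that converge locally uniformly to $3w^2-1$, with $V_j\ge c>0$ outside a fixed ball. Any normalised solutions of $(-\Delta+V_j)\psi_j=0$ decay exponentially, uniformly in $j$. A subsequence therefore converges to a nonzero element of $\operatorname{span}(\partial_iw)$. Hence, for large $j$, no such $\psi_j$ is orthogonal to all the $\partial_iu_j$.

We apply this twice.

* With $V_j=3u_j^2-1$, it gives $\ker H_{u_j}=\operatorname{span}(\partial_iu_j)$.
* Let $u_j'$ be another element of $\mathcal M$, translated to minimise $|u_j-u_j'|$. By uniqueness of $w$ and the exponential decay, $u_j'\to w$ as well. The difference $u_j-u_j'$ is orthogonal to all the $\partial_iu_j$. It solves the linear equation with $V_j=u_j^2+u_ju_j'+u_j'^2-1$. So it vanishes for large $j$.

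Thus, for large $L$, the set $\mathcal M$ is a single translation orbit, and Theorem B applies with $m=3$. Translations act freely because $u$ is localised. By uniqueness, the Gram matrix $\langle\partial_iu,\partial_ku\rangle$ is invariant under the symmetries of the cube, so it is a multiple of the identity. Hence
$$\mathrm{vol}_3(\mathcal M)=L^3\big(\|\nabla u\|_{L^2}^2/3\big)^{3/2}.$$
Theorems A and B give the formula. ∎
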